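# Homotopy rigidity of graph C\*-algebras and the conjectures of Abrams–Tomforde and Hazrat

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that homotopy equivalent graph C\*-algebras are isomorphic, and that the same holds equivariantly for the gauge action. We deduce the Abrams–Tomforde isomorphism and Morita equivalence conjectures, and the C\*-algebraic form of Hazrat's classification conjecture, for all countable graphs.

## 1. Introduction

All graphs are countable. Sinks, sources, infinite emitters and cycles without exits are allowed. We write $L(E)$ for the complex Leavitt path algebra of $E$, $C^*(E)$ for its graph C\*-algebra, and $\gamma$ for the gauge action of $\mathbb T$.

### Previous results

Abrams and Tomforde [AT] conjectured that a ring isomorphism $L(E)\cong L(F)$ forces $C^*(E)\cong C^*(F)$, and likewise for Morita equivalence. They proved this for acyclic graphs and for row-finite graphs with simple algebras. Ruiz and Tomforde [RT] treated classes already classified by ideal-related K-theory. Eilers, Restorff, Ruiz and Sørensen [ERRS2] settled the case of finitely many vertices, using their classification of unital graph C\*-algebras. To my knowledge, the general case has remained open.

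Hazrat [H1, H2] conjectured that the ordered $\mathbb Z[x^{\pm1}]$-module $K_0^{\rm gr}(L(E))=K_0^{\mathbb T}(C^*(E))$ classifies the graded algebras $L(E)$ of finite graphs. The analytic form of the conjecture says that it classifies $(C^*(E),\gamma)$; see [CH] and [BDR, Conjecture 1.3]. Bilich and Dor-On [BD] recently disproved the algebraic form.

Bratteli and Kishimoto [BK] proved the stable analytic form for primitive matrices, and I understand that Eilers and Szabó have announced the irreducible case. There are also results for amplified graphs [ERS] and graphs with disjoint cycles [V2]. For general essential matrices, Bilich, Dor-On and Ruiz [BDR] obtained an equivariant stable *homotopy equivalence*. Without the gauge action, Bentmann and Meyer [BM] obtained a classification up to homotopy equivalence, which gives stable isomorphism in the purely infinite case.

### New results

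**Theorem A.** *Let $E,F$ be countable graphs. If $L(E)\cong L(F)$ as rings, then $C^*(E)\cong C^*(F)$. If $L(E)$ and $L(F)$ are Morita equivalent, then $C^*(E)\otimes\mathbb K\cong C^*(F)\otimes\mathbb K$.*

The *scale* of $K_0^{\mathbb T}(A)$ is the set of classes of projections in $A^{\mathbb T}$. For unital graph algebras, an order isomorphism preserves the scale exactly when it preserves $[1]$.

**Theorem B.** *Let $E,F$ be countable graphs. Every scale-preserving isomorphism $K_0^{\mathbb T}(C^*(E))\to K_0^{\mathbb T}(C^*(F))$ of ordered $\mathbb Z[x^{\pm1}]$-modules is induced by a gauge-equivariant isomorphism $C^*(E)\to C^*(F)$.*

*If $E,F$ are finite without sinks or sources, their adjacency matrices are shift equivalent if and only if*
$$(C^*(E)\otimes\mathbb K,\gamma\otimes\mathrm{id})\cong(C^*(F)\otimes\mathbb K,\gamma\otimes\mathrm{id}).$$

Both rest on the following result, proved in a sharper form as Theorem 7.2.

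**Theorem C.** *Homotopy equivalent graph C\*-algebras are isomorphic. Gauge-equivariantly homotopy equivalent graph C\*-algebras are gauge-equivariantly isomorphic.*

### Method

We start from the proof of Cuntz splice invariance in [ERRS1, §5]. There one takes a finite piece of the graph and finds an isomorphism of *relative* graph algebras for that piece. One then matches the gap projections and glues the isomorphism to the rest of the graph.

We apply this to arbitrarily large finite pieces of a single graph, in order to approximate an endomorphism by automorphisms. These automorphisms need not be inner, and Elliott's intertwining argument does not require them to be. This reduces the problem to finite graphs, where we can induct over ideals.

## 2. Preliminaries

Put $A=C^*(E)$ and $B=C^*(F)$. The generators satisfy $s_e^*s_e=p_{r(e)}$ and $q_e:=s_es_e^*\le p_{s(e)}$. We identify $L(E)$ with $\operatorname{span}\{s_\mu s_\nu^*\}\subseteq A$, and use the basic theory in [Ra, AAS] freely.

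Fix $\Gamma=\{1\}$ or $\Gamma=\mathbb T$. A *morphism* is a $\Gamma$-equivariant \*-homomorphism. Homotopies are through morphisms, and limits of maps are pointwise in norm. We write $U_0$ for the identity component of a unitary group, and $\langle p\rangle$ for the closed ideal generated by $p$.

For representations on Hilbert modules, $\pi\sim\pi'$ means that there are unitaries $W_n$ such that, for every $a$, the operators $W_n\pi(a)W_n^*-\pi'(a)$ are compact and tend to $0$. This is an equivalence relation. We quote four results.

* **(Q1)** [AMP] For a finite graph, the Murray–von Neumann monoid of its C\*-algebra is generated by the vertex projections.
* **(Q2)** (Kirchberg–Phillips [Ph]) Homotopic unital endomorphisms of a unital Kirchberg algebra are approximately unitarily equivalent.
* **(Q3)** (Voiculescu [Vo]) Let $\mathcal A\subseteq\mathbb B(H)$ be a separable unital C\*-algebra and $\tau$ a unital representation vanishing on $\mathcal A\cap\mathbb K(H)$, with both Hilbert spaces separable. Then $\mathrm{id}\sim\mathrm{id}\oplus\tau$.
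* **(Q4)** (Kasparov [Ka]) Let $O,D$ be separable unital C\*-algebras with $O$ nuclear. Let $\tau$ be a faithful unital representation of $O$ on $\ell^2$ of infinite multiplicity. Then $\tau\otimes1_D\sim(\tau\otimes1_D)\oplus\rho$ for every unital representation $\rho$ of $O$ on a countably generated Hilbert $D$-module.

### Finite pieces

For a finite subgraph $G\subseteq E$, let $L_G$ and $A_G$ be the \*-algebra and C\*-algebra generated by its vertices and edges. The *gap projections* are
$$g_v=p_v-\sum_{e\in G^1,\ s(e)=v}q_e\qquad(v\in G^0).$$
By [MT, §3], $A_G$ is a relative graph algebra. That is, it is universal for the Toeplitz relations of $G$ together with those relations $g_v=0$ that hold in $A$.

Moreover, $A_G=C^*(\tilde G)$ equivariantly, and $L_G=L(\tilde G)$, for a finite graph $\tilde G$. Its vertex projections are the nonzero elements among $g_v$ and $p_v-g_v$. Its edges are the nonzero products of an $s_e$ with one of these on the right. The $g_v$ are sinks, so $G$ and $\tilde G$ have the same cycles.

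**Lemma 2.1.**

(a) *Two morphisms $A_G\to B$ that are sufficiently close on the generators are homotopic.*

(b) *Every morphism $A_G\to B$ is a limit of morphisms into subalgebras $B_{G'}$ with $G'\subseteq F$ finite.*

(c) *A morphism $\theta:A_G\to A$ is homotopic to the inclusion if and only if there are $w\in U_0((A^\Gamma)^\sim)$ and $u_e\in U_0(q_eA^\Gamma q_e)$ with*
$$w\theta(p_v)w^*=p_v,\qquad w\theta(s_e)w^*=u_es_e\qquad(v\in G^0,\ e\in G^1).$$

*Proof.* A morphism on $A_G$ amounts to a finite orthogonal family of $\Gamma$-invariant projections, the images of the $q_e$ and nonzero $g_v$, together with partial isometries between prescribed sums of them. The partial isometries must have degree one if $\Gamma=\mathbb T$.

Close orthogonal families are conjugate by a unitary close to $1$, and a path of such families is implemented by a path of unitaries starting at $1$. Two of our partial isometries with the same source and range differ by an invariant unitary in the range corner. This gives (a) and (c).

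For (b), perturb the projections into some $B_{G'}^\Gamma$. Approximate the partial isometries by elements of $B_{G'}$, of degree one if $\Gamma=\mathbb T$. Cut these down by the new projections and take polar decompositions. ∎

For morphisms $\phi,\phi':A\to B$, write $\phi\simeq\phi'$ if their restrictions to every $A_G$ are homotopic. By (a) and (b), this relation respects composition, and its classes are closed under limits. Call $\phi$ an *equivalence* if there is a morphism $\psi$ with $\psi\phi\simeq\mathrm{id}$ and $\phi\psi\simeq\mathrm{id}$.

We use Elliott's intertwining argument in the following form.

**Lemma 2.2.** *Let $\mathcal X$ and $\mathcal Y$ be nonempty sets of morphisms $A\to B$ and $B\to A$. Suppose that $\mathrm{id}_A\in\overline{\mathcal Y\phi}$ for all $\phi\in\mathcal X$, and $\mathrm{id}_B\in\overline{\mathcal X\psi}$ for all $\psi\in\mathcal Y$. Then every element of $\mathcal X$ is a limit of isomorphisms belonging to $\overline{\mathcal X}$.*

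*Proof.* Fix $\phi_1\in\mathcal X$, a finite set $S_1\subseteq A$, and $\varepsilon>0$. Choose recursively $\psi_n\in\mathcal Y$, $\phi_{n+1}\in\mathcal X$, and increasing finite sets $S_n\subseteq A$, $T_n\subseteq B$ with dense unions. Require $\phi_n(S_n)\subseteq T_n$, $\psi_n(T_n)\subseteq S_{n+1}$, and
$$\|\psi_n\phi_n(a)-a\|<2^{-n}\varepsilon,\qquad\|\phi_{n+1}\psi_n(b)-b\|<2^{-n}\varepsilon\qquad(a\in S_n,\ b\in T_n).$$
Then $\phi_{n+1}-\phi_n$ on $S_n$, and $\psi_{n+1}-\psi_n$ on $T_n$, are bounded by $2^{1-n}\varepsilon$. So both sequences converge, and the limits are mutually inverse. On $S_1$, $\lim\phi_n$ is within $2\varepsilon$ of $\phi_1$. ∎

## 3. Circles

A degree-one map of the circle need not be a limit of homeomorphisms. This section removes that obstruction. Assume here that $\Gamma=\{1\}$.

For a projection $p\in A$, let $J(p)$ be the ideal generated by all projections $q$ with $\langle q\rangle\subsetneq\langle p\rangle$. Put
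$$Q(p)=pAp/pJ(p)p.$$
Call $p'$ a *core* of $p$ if there is $t$ with $t^*t=p'$, $tt^*\le p$ and $\langle p-tt^*\rangle\subsetneq\langle p'\rangle=\langle p\rangle$. Then $\operatorname{Ad}t$ induces an isomorphism $Q(p')\to Q(p)$.

Every projection over $A$ is equivalent to one over some $A_G$. Hence an equivalence $\phi$ induces an isomorphism of Murray–von Neumann monoids. Now $\langle q\rangle\subseteq\langle p\rangle$ holds exactly when $[q]\le n[p]$ for some $n$. So $\phi$ preserves cores and induces maps $\phi_p:Q(p)\to Q(\phi(p))$. If $p'$ is a core of $p$, then $\phi_p$ is bijective if and only if $\phi_{p'}$ is.

A vertex $v$ is *cyclic* if it is the base of exactly one return path $c$. Its strongly connected component is then the cycle $c$, all of whose vertices are cyclic.

**Lemma 3.1.** *For such $v$, there is a unique \*-homomorphism $\chi_v:p_vAp_v\to C(\mathbb T)$ sending $s_c$ to the coordinate function $z$. It induces an isomorphism $Q(p_v)\cong C(\mathbb T)$.*

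*Proof.* Let $N$ be the ideal of $p_vAp_v$ generated by $d=p_v-s_cs_c^*$. A path from $v$ that ends on $c$ is an initial segment of $ccc\cdots$. So for $s_\mu s_\nu^*\in p_vAp_v$ and large $n$, the product $s_\mu s_\nu^*s_c^n$ is zero or a positive power of $s_c$.

It follows that $p_vAp_v/N$ is generated by the unitary image of $s_c$, and that $as_c^n\to0$ for $a\in N$. In particular $p_v\notin N$. Gauge invariance gives $p_vAp_v/N=C(\mathbb T)$, which proves existence and uniqueness of $\chi_v$. It also follows that $d\in J(p_v)$.

Conversely, suppose $\langle q\rangle\subsetneq\langle p_v\rangle$. The ideal $\langle q\rangle$ is gauge invariant, since $q$ is homotopic to each $\gamma_t(q)$. So $\chi_v(p_v\langle q\rangle p_v)$ is $0$ or $C(\mathbb T)$. In the second case $p_v=a+b$ with $a\in N$ and $b\in\langle q\rangle$. Then $s_c^{*n}bs_c^n\to p_v$, a contradiction. Thus $p_vJ(p_v)p_v=N$. ∎

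In particular, the vertex projections on $c$ are cores of one another.

**Lemma 3.2.** *Let $\phi:A\to B$ be an equivalence and $v$ a cyclic vertex. Then $q=\phi(p_v)$ has a core $p_w$ with $w$ cyclic. The image of $\phi(s_c)$ in $Q(q)\cong C(\mathbb T)$ has winding number $\pm1$.*

*Proof.* By Lemma 2.1(c), we can choose an inverse equivalence $\psi$ such that $\psi(q)=p_v$ and $\psi\phi(s_c)$ is homotopic to $s_c$ through isometries of $p_vAp_v$. Then $\omega=\chi_v\psi:qBq\to C(\mathbb T)$ is unital and factors through $Q(q)$. It sends $\phi(s_c)$ to a unitary of winding number $1$.

A projection in $qBq$ is mapped by $\omega$ to $1$ if it is full in $qBq$, and to $0$ otherwise. Hence every projection mapped to $1$ is a core of $q$.

By (Q1), $q$ is an orthogonal sum of projections equivalent to vertex projections of some $\tilde G$, where $G\subseteq F$ is finite. One summand is mapped to $1$. Let $q_1$ be the corresponding vertex projection, and transport $\omega$ to $q_1Bq_1$. Its range is unchanged, so some $q_1s_\mu s_\nu^*q_1$ has non-scalar image.

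Now $q_1$ commutes with all $s_\alpha s_\alpha^*$. Hence $\mu\ne\nu$, and the projections $q_1s_\mu s_\mu^*$ and $q_1s_\nu s_\nu^*$ both map to $1$. They are not orthogonal, so we may assume $\mu=\nu\beta$, where $\beta$ is a nonempty closed path at $w=r(\mu)$.

Since $|\mu|\ge1$, we have $s_\mu s_\mu^*\le q_1$. So $p_w$ is a core of $q$. Two return paths at $w$ would give two orthogonal full projections in $qBq$, which is impossible. Thus $w$ is cyclic. The last assertion follows because winding numbers multiply. ∎

Call an equivalence $\phi$ *tame* if $\phi_{p_v}$ is bijective for every cyclic $v$. It suffices to check one vertex on each such cycle. **When $\Gamma=\mathbb T$, we call every equivalence tame.**

**Lemma 3.3.** *Isomorphisms are tame, and composites of tame equivalences are tame. For every equivalence $\phi$ there is a tame $\phi'\simeq\phi$.*

*Proof.* We may assume $\Gamma=\{1\}$. The first claim is clear, and the second follows from Lemma 3.2.

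For the third, choose one vertex $v$ on each cycle $c$ of cyclic vertices. By Lemma 3.2 there is an exponential unitary $y_v\in\phi(p_v)B\phi(p_v)$ such that $y_v\phi(s_c)$ maps to $z^{\pm1}$ in $Q(\phi(p_v))$. Put $y_v=\phi(p_v)$ at all other vertices. Define $\phi'(p_v)=\phi(p_v)$ and $\phi'(s_e)=y_{s(e)}\phi(s_e)$. Then $\phi'\simeq\phi$, and $\phi'(s_c)=y_v\phi(s_c)$ at each chosen vertex. ∎

## 4. An absorption lemma

Let $v$ range over a finite set, and let $H_v$ be separable Hilbert spaces with unit vectors $\delta_v$. Let $e_v$ be the projection onto $\mathbb C\delta_v$. Let $\mathcal A$ be a separable nuclear unital C\*-algebra with
$$\mathcal K:=\bigoplus_v\mathbb K(H_v)\subseteq\mathcal A\subseteq\bigoplus_v\mathbb B(H_v).$$
Let $D$ be a separable unital C\*-algebra with full projections $p_v$. Put $\mathcal H=\bigoplus_vH_v\otimes p_vD$ and $\pi_0(a)=a\otimes1$.

**Lemma 4.1.** *Let $\pi$ be a unital representation of $\mathcal A$ on $\mathcal H$. Suppose that $\pi(a)-\pi_0(a)$ is compact for all $a$, and $\pi(e_v)=\pi_0(e_v)$ for all $v$. Then $\pi\sim\pi_0$.*

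*Proof.* If $\mathcal A=\mathcal K$, the two representations are unitarily equivalent. Assume $\mathcal A\ne\mathcal K$. Call a unital representation of $\mathcal A$ on a countably generated Hilbert $D$-module *singular* if it vanishes on $\mathcal K$.

*Step 1: $\pi_0\sim\pi_0\oplus\rho$ for singular $\rho$.* Let $\tau_v$ be a faithful representation, of infinite multiplicity, of the image of $\mathcal A$ in the Calkin algebra of $H_v$. This is zero if $\dim H_v<\infty$. By (Q3),
$$\pi_0\sim\pi_0\oplus\bigoplus_v\tau_v\otimes1_{p_vD}.$$
Fullness gives $\ell^2\otimes p_vD\cong\ell^2\otimes D$ [La, Chapter 7]. So the added summand is $\tau\otimes1_D$, where $\tau=\bigoplus\tau_v$ is faithful on $\mathcal A/\mathcal K$. Apply (Q4).

*Step 2: $\pi\sim\pi\oplus\rho$ for singular $\rho$.* Apply Step 1 to the infinite multiple $\rho^\infty$. It shows that $\pi$ is unitarily equivalent to $(\pi_0\oplus\rho^\infty)+k$, with $k$ compact-valued. Let $W_n$ be the unitary that inserts an extra copy of $\rho$ in the $n$th place of $\rho^\infty$. It intertwines $(\pi_0\oplus\rho^\infty)\oplus\rho$ with $\pi_0\oplus\rho^\infty$, and $W_n(k(a)\oplus0)W_n^*\to k(a)$.

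*Step 3: $\pi\oplus\rho\sim\pi_0\oplus\rho'$ for some singular $\rho,\rho'$.* By the Choi–Effros theorem, $\mathcal A\to\mathcal A/\mathcal K$ has a unital completely positive section. Dilate it for each $v$. This gives a unital representation $\sigma$ of $\mathcal A$ on $\bigoplus_v(H_v\oplus H_v')$ that vanishes on $\mathcal K$ and satisfies $\sigma_{11}(a)-a\in\mathcal K$. Its off-diagonal entries are compact, because
$$\sigma_{21}(a)^*\sigma_{21}(a)=\sigma_{11}(a^*a)-\sigma_{11}(a)^*\sigma_{11}(a).$$

Put $\hat H_v=H_v\oplus H_v\oplus H_v'$ and $\hat{\mathcal K}=\bigoplus_v\mathbb K(\hat H_v)$. Let
$$\mathcal M_0=\mathcal A\oplus\mathcal A\oplus\bigoplus_v\mathbb B(H'_v),\qquad\mathcal M=\mathcal M_0+\hat{\mathcal K},$$
where $\mathcal M_0$ acts diagonally. Represent $\mathcal M_0$ on $\mathcal H\oplus\mathcal H\oplus\bigoplus_vH_v'\otimes p_vD$ by
$$\Pi(a,a',b)=\pi(a)\oplus\pi_0(a')\oplus(b\otimes1).$$
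For $\xi=(a\delta_v,\eta,\zeta)\in\hat H_v$, define
$$T\xi=\big(\pi(a)(\delta_v\otimes p_v),\ \eta\otimes p_v,\ \zeta\otimes p_v\big).$$
Since $\pi(e_v)=\pi_0(e_v)$, we have $\langle T\xi,T\xi'\rangle=\langle\xi,\xi'\rangle p_v$, and different $v$ give orthogonal vectors. In particular $T$ is well defined.

Thus $|\xi\rangle\langle\xi'|\mapsto|T\xi\rangle\langle T\xi'|$ represents $\hat{\mathcal K}$ by compact operators. This representation agrees with $\Pi$ on $\mathcal M_0\cap\hat{\mathcal K}$, and $\Pi(m)T\xi=T(m\xi)$ for $m\in\mathcal M_0$. So the two combine to a representation $\Pi$ of $\mathcal M$.

Let $Z$ interchange the first two summands of each $\hat H_v$. Put $\alpha(a)=a\oplus\sigma(a)$ and $\alpha'(a)=Z\alpha(a)Z$. Both lie in $\mathcal M$. Moreover $\Pi\alpha=\pi\oplus\rho$ and $\Pi\alpha'\cong\pi_0\oplus\rho'$, with $\rho,\rho'$ singular.

Choose an approximate unit $(h_n)$ of $\mathcal K$ that is quasicentral for $\mathcal A$, and set
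$$Z_n=\begin{pmatrix}\sqrt{1-h_n^2}&h_n\\h_n&-\sqrt{1-h_n^2}\end{pmatrix}\oplus1\in\mathcal M.$$
Write $\alpha(a)=(a\oplus a\oplus\sigma_{22}(a))+k'(a)$ with $k'(a)\in\hat{\mathcal K}$. The commutators of the self-adjoint unitaries $Z_n$ with the first term are compact and tend to zero. Also $Z_n\to Z$ strongly, so $Z_nk'(a)Z_n\to Zk'(a)Z$ in norm. Hence $Z_n\alpha(a)Z_n-\alpha'(a)$ lies in $\hat{\mathcal K}$ and tends to zero. Applying $\Pi$ proves Step 3.

Combining the steps, $\pi\sim\pi\oplus\rho\sim\pi_0\oplus\rho'\sim\pi_0$. ∎

## 5. Rokhlin towers

Let $C$ be a finite strongly connected graph that has an edge and is not a single cycle. Let $\mathcal D_m\subseteq C^*(C)$ be spanned by the $s_\mu s_\nu^*$ with $|\mu|=|\nu|=m$ and $s(\mu)=s(\nu)$. On $\mathcal D=\overline{\bigcup\mathcal D_m}$, the formula $\lambda_C(a)=\sum_es_eas_e^*$ defines a unital endomorphism.

The next lemma is of a known type, and its proof follows [BKRS, Ki, BK].

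**Lemma 5.1.** *Given $N$ and $\varepsilon>0$, there are integers $h_1,h_2\ge N$, projections $e_{i,j}\in\mathcal D$ $(i=1,2;\ j\in\mathbb Z/h_i)$ with sum $1$, and a unitary $y\in\mathcal D$, such that*
$$\|y-1\|<\varepsilon,\qquad y\lambda_C(e_{i,j})y^*=e_{i,j+1}.$$
*Some of the projections may be zero.*

*Proof.* Write $\lambda=\lambda_C$. Suppose $C$ has period $d$, and let $z_0$ be the sum of the vertex projections in one periodic class. Then $(z_0\mathcal D,\lambda^d)$ is the system associated with the primitive graph of paths of length $d$ on that class. A solution $(e_{i,j},y)$ there gives the solution $(\lambda^k(e_{i,j}),\ y+1-z_0)$ for $C$, where $0\le k<d$.

So assume that the adjacency matrix $M$ is primitive. Let $\beta>1$ be its Perron value, so that $\beta^{-m}M^m\to\mathbf r\mathbf l^{\mathsf T}$ for positive eigenvectors $\mathbf r,\mathbf l$.

*Step 1. For all $n,K\ge1$ there are orthogonal projections $f_i\in\mathcal D$, $i\in\mathbb Z/n$, with*
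$$\|\lambda(f_i)-f_{i+1}\|\le\pi/K,\qquad1-\sum f_i\precsim f_0.$$

Choose a multiple $P>K$ of $n$ such that $L:=P+K+1<P':=P+P/n$.

The simple summands of $\mathcal D_m$ are indexed by pairs of vertices, so a projection $p\in\mathcal D_m$ has a rank matrix $R$. In $\mathcal D_{m+1}$, the projections $p$ and $\lambda(p)$ have rank matrices $RM$ and $MR$. Put $\tau(p)=\beta^{-m}\mathbf l^{\mathsf T}R\mathbf r$. On diagonal projections this is the Parry measure of the edge shift, which is ergodic and nonatomic.

The classical Rokhlin lemma gives a set of measure greater than $1/P'$ with $L$ disjoint consecutive translates. Approximate it by a clopen set, remove the overlaps, and translate it to nonnegative coordinates. We get a projection $p\in\mathcal D_m$ with $\tau(p)>1/P'$ and with $p,\dots,\lambda^{L-1}(p)$ orthogonal.

Choose positive integers $a,b$ with $1/P'<a\beta^{-b}<\tau(p)$. For $m'=m+2k$, the rank matrix of $\lambda^k(p)$ in $\mathcal D_{m'}$ is $M^kRM^k$. This is entrywise asymptotic to $\tau(p)M^{m'}$. So for large $k$ there is a projection $e\le\lambda^k(p)$ with rank matrix $aM^{m'-b}$, and $[1]\le P'[e]$.

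This rank matrix commutes with $M$, so there is $t\in\mathcal D$ with $t^*t=e$ and $tt^*=\lambda(e)$. The elements $t,\dots,\lambda^{L-2}(t)$ generate a copy of $M_L(\mathbb C)$. In a suitable basis $\xi_0,\dots,\xi_{L-1}$, the map $\lambda$ acts on matrices supported on the first $L-1$ vectors as conjugation by the shift $S\xi_j=\xi_{j+1}$.

Following Berg's technique, define orthonormal vectors
$$\eta_j=\sin\tfrac{\pi j}{2K}\,\xi_j+\cos\tfrac{\pi j}{2K}\,\xi_{j+P}\quad(0\le j<K),\qquad\eta_j=\xi_j\quad(K\le j<P).$$
With indices modulo $P$, the vectors $S\eta_j-\eta_{j+1}$ are orthogonal and have norm at most $\pi/2K$. Let $f_i$ project onto the span of the $\eta_j$ with $j\equiv i\pmod n$. The norm estimate follows, and
$$\Big[1-\sum f_i\Big]=[1]-P[e]\le(P/n)[e]=[f_0].$$

*Step 2.* Work in $\ell^\infty(\mathcal D)/c_0(\mathcal D)$. Letting $K\to\infty$ gives orthogonal projections $f_i$, $i\in\mathbb Z/n$, with $\lambda(f_i)=f_{i+1}$. It also gives $V$ with $V^*V=f:=1-\sum f_i$ and $VV^*\le f_0$.

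We may arrange $\lambda^n(V)=V$. To do so, start with a tower of height $nk$, group its levels modulo $n$, and replace $V$ by $k^{-1/2}\sum_{j<k}\lambda^{jn}(V)$. The conditions persist, and now $\|\lambda^n(V)-V\|\le2/\sqrt k$. A diagonal sequence gives equality.

Put $V_i=\lambda^i(V)$. The projections $f_i-V_iV_i^*$ form a cyclic tower of height $n$. If $f\neq0$, the complement of this tower is the unit of $C^*(V_0,\dots,V_{n-1})\cong M_{n+1}(\mathbb C)$. On this algebra $\lambda=\operatorname{Ad}(1\oplus S_n)$, where $S_n$ is the cyclic shift.

The eigenvalues of $1\oplus S_n$ are $\exp(2\pi ij/n)$ for $0\le j\le n$. These are within $2\pi/n$ of the corresponding eigenvalues of $S_{n+1}$. So there is a unitary $y$ with $\|y-1\|\le2\pi/n$ such that $y(1\oplus S_n)$ is conjugate to $S_{n+1}$. Extend $y$ by $1$. This gives a second tower, of height $n+1$, for $\operatorname{Ad}y\circ\lambda$.

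Finally take $n$ large, lift the partition of unity and $y$ to sequences, and pass to a distant term. A further small correction of $y$ makes the relations exact. ∎

## 6. Finite graphs

In this section $E$ is finite. Put $\mathcal R=\bigoplus_vp_vA^\Gamma p_v$. For $u\in U_0(\mathcal R)$, the *twist* $\theta_u$ is the morphism defined by
$$\theta_u(p_v)=p_v,\qquad\theta_u(s_e)=us_e.$$
Twists are homotopic to the identity, and $\theta_u\theta_y=\theta_{\theta_u(y)u}$. If $\theta_u$ is bijective, its inverse is the twist by $\theta_u^{-1}(u^*)$.

The components of $u$ at sinks are irrelevant, and the others are $p_vu=\sum_{s(e)=v}\theta_u(s_e)s_e^*$. This formula shows that a morphism which fixes the vertex projections and is close enough to a twist is itself a twist, by a nearby unitary.

**Proposition 6.1.** *Every tame twist is a limit of bijective twists.*

Choose a minimal nonempty hereditary set $C\subseteq E^0$, and regard it as a subgraph. It is a sink, a cycle, or a graph as in Section 5. Put
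$$p_C=\sum_{v\in C}p_v,\qquad D=p_CAp_C=C^*(C),\qquad I=\langle p_C\rangle.$$
Every twist $\theta$ preserves $D$ and $I$. Write $\bar\theta$ for the induced map on $A/I$.

Let $\mathcal P$ consist of the paths that meet $C$ exactly at their final vertex, including the vertices of $C$. Then $Ap_C=\bigoplus_{\mu\in\mathcal P}s_\mu D$ as a Hilbert $D$-module, and its algebra of compact operators is $I$. The projections
$$R_k=\sum_{\mu\in\mathcal P,\ |\mu|\le k}s_\mu s_\mu^*$$
form an approximate unit of $I$. We use the following criterion.

> (∗) A twist $\theta$ is bijective if $\bar\theta=\mathrm{id}$, $\theta|_D$ is bijective, and $(\theta(R_k))$ is an approximate unit of $I$.

Indeed, put $t_\mu=\theta(s_\mu)$. Each $a\in I$ is a limit of finite sums $\sum_{\mu,\nu\in\mathcal P}t_\mu(t_\mu^*at_\nu)t_\nu^*$, and $t_\mu^*at_\nu\in D$. So $\theta(I)=I$. Also $\theta|_I$ is injective, because $D$ is a full corner of $I$.

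**Lemma 6.2.** *A tame twist $\theta$ with $\bar\theta=\mathrm{id}$ is a limit of bijective twists $\theta_n$ with $\bar\theta_n=\mathrm{id}$.*

*Proof.* Write $\theta=\theta_u$ with $u\in1+\mathcal J$, where $\mathcal J=\mathcal R\cap I$.

**Case 1: $\Gamma=\{1\}$.** We first show that $\theta|_D$ is a limit of automorphisms $\beta_n$ of $D$ that fix the vertex projections.

* If $C$ is a sink, this is trivial.
* If $C$ is a cycle, then $D$ is a matrix algebra over $p_vDp_v=Q(p_v)$. Tameness makes $\theta|_D$ an automorphism.
* Otherwise $D$ is a Kirchberg algebra. Apply (Q2), and correct the implementing unitaries slightly so that they commute with the $p_v$.

Let $G$ be obtained from $E$ by deleting the edges of $C$. Then $A_G=C^*(G)$. For $v\in C$, put $H_v=\ell^2\{\mu\in\mathcal P:r(\mu)=v\}$, so that
$$Ap_C=\bigoplus_{v\in C}H_v\otimes p_vD.$$
Each $p_v$ is full in $D$. Left multiplication by $A_G$ on this module comes from its path representation on $\bigoplus H_v$. Let $\mathcal A$ be the image of the path representation. It is nuclear and contains $\bigoplus\mathbb K(H_v)$, and $p_v$ has rank one for $v\in C$.

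The kernel of $A_G\to\mathcal A$ is $\{a\in A_G:aI=0\}$. It is gauge invariant, hence generated by vertex projections, which $\theta$ fixes. So left multiplication by $\theta(a)$ defines a second representation $\pi$ of $\mathcal A$. It satisfies the hypotheses of Lemma 4.1.

We therefore get unitaries $W_n$ in the multiplier algebra $M(I)$ such that, for $a\in A_G$,
$$k_n(a):=W_n\pi_0(a)W_n^*-\pi(a)\in I,\qquad k_n(a)\to0.$$
The map $\theta_n=\theta+k_n:A_G\to A$ is a \*-homomorphism, since its composite with the embedding $A\to M(I)\oplus A/I$ is one. After multiplying $W_n$ by unitaries in $1+I$ tending to $1$, we may assume that $\theta_n$ fixes all $p_v$.

Define $\theta_n(s_e)=\beta_n(s_e)$ on the edges of $C$. The Cuntz–Krieger relations hold at every vertex, so $\theta_n$ extends to $A$. We have $\theta_n\to\theta$ and $\bar\theta_n=\mathrm{id}$, so $\theta_n$ is eventually a twist. Since $\theta_n(R_k)=W_nR_kW_n^*$, it is bijective by (∗).

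**Case 2: $\Gamma=\mathbb T$, and $C$ is a sink or a cycle.** Every twist multiplies the edges of $C$ by scalars, so it is bijective on $D$. The spectral subspaces of $D$ are finite-dimensional, and hence so is $R_kA^{\mathbb T}R_k$.

By approximation we may assume that $u$ belongs to the group $U_k$ of unitaries in $1+R_k\mathcal JR_k$, for some $k\ge1$. This group is a connected real analytic manifold. The determinant of $R_k\theta_u(R_k)R_k$ in $R_kA^{\mathbb T}R_k$ is an analytic function of $u\in U_k$, equal to $1$ at $u=1$. So after a further small perturbation it is nonzero. With $Y_n=1-\theta_u(R_n)$, this means that
$$\kappa:=\|R_kY_kR_k\|<1.$$

For $j\ge k$, the unitary $u$ commutes with $R_j$. Hence $t_e^*R_j=R_{j-1}t_e^*$ whenever $s(e)\notin C$. Let $\Omega_n$ be the set of paths of length $n$ that end outside $C$. It follows that
$$t_\mu^*R_l\in R_kA\qquad(l\ge k,\ n\ge l-k,\ \mu\in\Omega_n).$$

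The Cuntz–Krieger relations give
$$Y_{n+m}=\sum_{\mu\in\Omega_n}t_\mu Y_mt_\mu^*+\sum_\nu t_\nu t_\nu^*,$$
where $\nu$ runs over the paths of length less than $n$ that end at sinks outside $C$. The last sum annihilates $I$. Using the identity with $m=k$ and with $m=0$, we obtain
$$R_lY_{n+k}R_l\le\kappa\sum_{\mu\in\Omega_n}R_lt_\mu t_\mu^*R_l=\kappa R_lY_nR_l\qquad(n\ge l-k).$$
Thus $Y_nR_l\to0$ for each $l$, and (∗) applies.

**Case 3: $\Gamma=\mathbb T$, and $C$ is as in Section 5.** We adapt the stability argument of Herman and Ocneanu [HO].

Let $\lambda(a)=\sum_{e\in E^1}s_eas_e^*$ on $\mathcal J$, and extend it unitally to the unitization. For a unitary $w\in1+\mathcal J$, the automorphism $\operatorname{Ad}w$ is the twist by $w\lambda(w)^*$. So it suffices to make $\|u\lambda(w)-w\|$ small.

Let $\mathcal J_k$ be spanned by the $s_\mu s_\nu^*$ with $|\mu|=|\nu|=k$, $s(\mu)=s(\nu)$ and $r(\mu)=r(\nu)\in C$. These finite-dimensional algebras increase and have dense union in $\mathcal J$. The unit of $\mathcal J_k$ is $R_k=\lambda^k(p_C)$, and $\lambda^k(\mathcal D)$ commutes with $\mathcal J_k$. We may assume $u\in1+\mathcal J_m$.

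Take $h_i,e_{i,j},y$ from Lemma 5.1. Put $u_j=u\lambda(u)\cdots\lambda^{j-1}(u)$, with $u_0=1$. Write $u_{h_i}=\exp(b_i)$, where $b_i\in\mathcal J_{m+h_i}$ is skew-adjoint and $\|b_i\|\le\pi$. Set
$$a_{i,j}=u_j\,\lambda^j\big(\exp((1-j/h_i)b_i)\big)\qquad(0\le j\le h_i).$$
Then $a_{i,0}=a_{i,h_i}$ and $\|u\lambda(a_{i,j})-a_{i,j+1}\|\le\pi/N$.

Choose $k$ so that $u$ and all $a_{i,j}$ lie in $1+\mathcal J_{k-1}$. Define unitaries
$$w=1+\sum_{i,j}(a_{i,j}-1)\lambda^k(e_{i,j}),\qquad Y=\lambda^k(y)+1-R_k.$$
For $a\in\mathcal D$ we have $R_k\lambda^{k+1}(a)=\lambda^k(\lambda_C(a))$. Therefore
$$uY\lambda(w)Y^*-w=\sum_{i,j}\big(u\lambda(a_{i,j})-a_{i,j+1}\big)\lambda^k(e_{i,j+1}).$$
The projections on the right are orthogonal and commute with the coefficients. So $\|u\lambda(w)-w\|\le\pi/N+2\varepsilon$. ∎

*Proof of Proposition 6.1.* We induct on $|E^0|$, the empty graph being trivial. The quotient $A/I$ is the algebra of the graph obtained by deleting the saturation of $C$. Its cycles are exactly the cycles of $E$ outside $C$. By the uniqueness in Lemma 3.1, a twist is tame if and only if the twists it induces on $D$ and $A/I$ are tame.

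Let $\theta_u$ be tame. By induction, a small perturbation $\exp(\bar b)\bar u$ of $\bar u$ defines a bijective twist of $A/I$, where $\bar b$ is small and skew-adjoint. Lift $\bar b$ to a small skew-adjoint $b\in\mathcal R$ with $bp_C=0$. Replacing $u$ by $\exp(b)u$, we may assume that $\theta=\theta_u$ is tame and $\bar\theta$ is bijective.

Let $\mathcal X$ and $\mathcal Y$ be the sets of tame twists inducing $\bar\theta$ and $\bar\theta^{-1}$. The set $\mathcal Y$ is nonempty: lift the unitary defining $\bar\theta^{-1}$ to some $y\in U_0(\mathcal R)$ with $yp_C=p_C$.

For $\phi\in\mathcal X$ and $\psi\in\mathcal Y$, Lemma 6.2 gives bijective twists $\alpha_n\to\psi\phi$ with $\bar\alpha_n=\mathrm{id}$. Then $\alpha_n^{-1}\psi\in\mathcal Y$, and
$$\|\alpha_n^{-1}\psi\phi(a)-a\|=\|\psi\phi(a)-\alpha_n(a)\|\to0.$$
The same argument applies to $\phi\psi$. By Lemma 2.2, $\theta$ is a limit of automorphisms in $\overline{\mathcal X}$, and these are twists. ∎

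## 7. Gluing, and the proof of Theorem C

The graphs are now arbitrary again.

**Proposition 7.1.** *Every tame $\theta:A\to A$ with $\theta\simeq\mathrm{id}$ is a limit of $\Gamma$-equivariant automorphisms $\alpha\simeq\mathrm{id}$.*

*Proof.* It suffices to approximate $\theta$ on the generators of a given $A_G$. Enlarge $G$ so that it contains the return path of each of its vertices that is cyclic in $E$. By Lemma 2.1(c), after an inner conjugation we may assume that
$$\theta(p_v)=p_v,\qquad\theta(s_e)=u_es_e,\qquad u_e\in U_0(q_eA^\Gamma q_e)\qquad(v\in G^0,\ e\in G^1).$$

Each $u_e$ is a product of exponentials. So for a sufficiently large finite $G'\supseteq G$, we can approximate it by some $u_e'\in U_0(q_eA_{G'}^\Gamma q_e)$. Choose $G'$ also to contain two return paths at each vertex of $G$ that has two in $E$. Put $u_e'=q_e$ for the other edges of $G'$. Then $\theta'(s_e)=u_e's_e$ defines a twist $\theta'$ of $A_{G'}=C^*(\widetilde{G'})$ that is close to $\theta$ on the generators of $A_G$.

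When $\Gamma=\{1\}$, we must make $\theta'$ tame. Let $c$ be a cycle whose vertices are cyclic in $G'$. If $c$ has no edge in $G$, then $\theta'$ fixes its edges and there is nothing to do.

Otherwise, by our choices, $c$ lies in $G$ and its base $v$ is cyclic in $E$. By uniqueness, $\chi_v$ restricts to the corresponding map for $\widetilde{G'}$. The function $\chi_v(\theta(s_c))$ is a homeomorphism of $\mathbb T$, and $\chi_v(\theta'(s_c))$ is close to it. If $e$ is the first edge of $c$, then $\chi_v$ maps $q_eA_{G'}q_e$ onto $C(\mathbb T)$. So multiplying $u_e'$ on the left by a unitary close to $q_e$ makes the two functions equal. These cycles are disjoint, so the corrections do not interfere.

By Proposition 6.1, there is now a bijective twist $\beta$ of $A_{G'}$ close to $\theta'$. It fixes the vertex projections of $\widetilde{G'}$. Hence it fixes both the $p_v$ and the gap projections $g_v$ of $G'$.

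We glue as in [ERRS1, §5]. Define
$$\alpha(p_v)=p_v,\qquad\alpha(s_e)=\begin{cases}\beta(s_e)&\text{if }e\text{ is an edge of }G',\\s_e&\text{otherwise.}\end{cases}$$
Since the gap projections are unchanged, this is a Cuntz–Krieger $E$-family. The same construction applied to $\beta^{-1}$ gives an inverse for $\alpha$. Applied to a path of twists from $\beta$ to the identity, it gives $\alpha\simeq\mathrm{id}$. ∎

**Theorem 7.2.** *For every equivalence $\phi:C^*(E)\to C^*(F)$ there is a $\Gamma$-equivariant isomorphism $\alpha\simeq\phi$.*

*Proof.* Let $\psi$ be an inverse equivalence. Let $\mathcal X$ and $\mathcal Y$ be the sets of tame morphisms in the $\simeq$-classes of $\phi$ and $\psi$. They are nonempty by Lemma 3.3.

For $\phi'\in\mathcal X$ and $\psi'\in\mathcal Y$, Proposition 7.1 gives automorphisms $\alpha_n\simeq\mathrm{id}$ converging to $\psi'\phi'$. Then $\alpha_n^{-1}\psi'\in\mathcal Y$ and $\alpha_n^{-1}\psi'\phi'\to\mathrm{id}$. The same holds in the other order. Lemma 2.2 gives an isomorphism $\alpha\in\overline{\mathcal X}$, and $\alpha\simeq\phi$. ∎

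Homotopy equivalences are equivalences, so Theorem C follows.

## 8. Proof of Theorem A

**Lemma 8.1.** *If $L(E)\cong L(F)$ as rings, then they are isomorphic as complex algebras.*

*Proof.* Write $L=L(E)=L_{\mathbb Q}\otimes_{\mathbb Q}\mathbb C$, where $L_{\mathbb Q}$ is the rational Leavitt path algebra. Let $p$ be a finite sum of vertex projections, and let $Z$ be the centre of $pLp$.

For a character $\omega$ of the centre of $pAp$, the map $z\mapsto(t\mapsto\omega(\gamma_t(z)))$ is a unital homomorphism $Z\to\mathbb C[t^{\pm1}]$. Idempotents and elements of subfields of $\mathbb C[t^{\pm1}]$ are constant. So idempotents and elements of subfields of $Z$ have degree zero.

The degree-zero part of $pLp$ is a directed union of finite-dimensional \*-algebras with matrix units in $L_{\mathbb Q}$. Hence:

1. Every idempotent of $Z$ belongs to $L_{\mathbb Q}$.
2. Every element of a subfield of $Z$ is a complex linear combination of idempotents of $Z$, namely its spectral projections.

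Let $\Phi:L\to L(F)$ be a ring isomorphism, and put $c*a=\Phi^{-1}(c\Phi(a))$ for $c\in\mathbb C$. Define a ring homomorphism $\Theta:L\to L$ by $\Theta(a\otimes c)=c*a$ for $a\in L_{\mathbb Q}$. Then $\Phi\Theta$ is complex linear, so it suffices to prove that $\Theta$ is bijective.

Suppose $\sum c_j*a_j=0$, where $a_j\in pL_{\mathbb Q}p$ and the $c_j$ are linearly independent over $\mathbb Q$. The elements $c*p$ form a subfield of $Z$. By (2), $p$ is an orthogonal sum of nonzero idempotents $f\in Z$ such that $(c_j*p)f=c_j'f$ for scalars $c_j'$ depending on $f$. The map $c\mapsto(c*p)f$ is injective, so the $c_j'$ are also independent over $\mathbb Q$. Now $\sum c_j'fa_j=0$, and (1) gives $fa_j=0$. Thus all $a_j$ vanish, and $\Theta$ is injective.

For surjectivity, choose a finite sum $p'$ of vertex projections of $F$ with $\Phi(p)\in p'L(F)p'$. Apply (2), for $F$, to $\Phi(c\,\Phi^{-1}(p'))$. Multiply by $\Phi(p)$ and pull back. This gives $cp=\sum c_i*f_i$ with idempotents $f_i\in Z$. By (1), $cp$ is in the range of $\Theta$. The range also contains $L_{\mathbb Q}$, so it is all of $L$. ∎

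**Lemma 8.2.** *To each algebra homomorphism $\Phi$ from $L(E)$ to a C\*-algebra $B$, one can assign a \*-homomorphism $\Phi^\sharp$ such that:*

(a) *on each $L_G$, the maps $\Phi$ and $\Phi^\sharp$ are joined by a pointwise continuous path of algebra homomorphisms;*

(b) *$\Phi^\sharp=\Phi$ if $\Phi$ is a \*-homomorphism;*

(c) *$(\beta\Phi)^\sharp=\beta\Phi^\sharp$ for every \*-homomorphism $\beta$ of C\*-algebras.*

*Proof.* For an idempotent $f$, let $f^\circ=f(f+f^*-1)^{-1}$ be its range projection. Then $(f-f^\circ)^2=0$. So $1+t(f-f^\circ)$ is a path of invertibles, and its endpoint conjugates $f$ to $f^\circ$.

Fix an enumeration of the vertices and edges in which each edge follows its endpoints. We treat them in turn. Each step changes $\Phi$ along a path of homomorphisms and leaves the treated generators fixed.

At a vertex $v$, put $f=\Phi(p_v)$ and conjugate $\Phi$ by $1+f-f^\circ$. This makes $\Phi(p_v)$ a projection. The treated generators are fixed, because $f$ and $f^\circ$ are orthogonal to the images of the treated vertices.

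At an edge $e$ with source $v$, let $g$ be the projection $\Phi(p_v)-\sum\Phi(q_{e'})$, summed over the treated edges $e'$ with source $v$. For an invertible $z\in gBg$, make the replacement
$$\Phi(s_{e'})\mapsto z\Phi(s_{e'}),\qquad\Phi(s_{e'}^*)\mapsto\Phi(s_{e'}^*)z^{-1}$$
on all untreated edges $e'$ with source $v$. This preserves the defining relations.

First use $z=g+f-f^\circ$ with $f=\Phi(q_e)$. This makes $q=\Phi(q_e)$ a projection. For $a=\Phi(s_e)$, the element $aa^*$ is then invertible in $qBq$. Next use the positive invertible $z=(aa^*)^{-1/2}+g-q$. This makes $\Phi(s_e^*)=\Phi(s_e)^*$. Both choices of $z$ are connected to $g$ through invertibles.

The resulting sequence of homomorphisms is eventually constant on each $L_G$. Let $\Phi^\sharp$ be its limit. Then (a) holds by construction, and (b) and (c) follow from the formulas. ∎

*Proof of Theorem A.* By Lemma 8.1, there is an algebra isomorphism $\Phi:L(E)\to L(F)$. Let $\Psi$ be its inverse. Extend $\Phi^\sharp$ and $\Psi^\sharp$ to \*-homomorphisms $\phi:A\to B$ and $\psi:B\to A$.

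Fix a finite $G\subseteq E$. On $L_G$, the map $\psi\phi$ is joined to $\psi\Phi$ through algebra homomorphisms. Since $\Phi(L_G)$ lies in some $L_{G'}$ with $G'\subseteq F$ finite, $\psi\Phi$ is in turn joined to $\Psi\Phi$, which is the inclusion.

The combined path is an algebra homomorphism $h:L(\tilde G)\to C([0,1],A)$. By Lemma 8.2(b) and (c), $h^\sharp$ is a homotopy of \*-homomorphisms with the same endpoints, and it extends to $A_G$. Hence $\psi\phi\simeq\mathrm{id}$, and likewise $\phi\psi\simeq\mathrm{id}$. Theorem 7.2 with $\Gamma=\{1\}$ gives $A\cong B$.

Abrams and Tomforde proved that the isomorphism statement for all countable graphs implies the Morita statement [AT, §9]. Indeed, Morita equivalence gives a ring isomorphism $L(SE)\cong L(SF)$ for the stabilized graphs, and $C^*(SE)\cong C^*(E)\otimes\mathbb K$. ∎

## 9. Proof of Theorem B

Take $\Gamma=\mathbb T$, and let $A_n$ be the spectral subspaces of $A$. Recall that $K_0^{\mathbb T}(A)$ is the $K_0$-group of the AF algebra
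$$A\rtimes_\gamma\mathbb T\cong C^*(E\times_1\mathbb Z)\cong\overline{\operatorname{span}}\{a\otimes e_{ij}:a\in A_{j-i},\ i,j\in\mathbb Z\}.$$
Here $x$ shifts both indices by one, and $A^{\mathbb T}$ is the $(0,0)$ corner. The classes $[p_v]$ generate the module, and $[q_e]=x[p_{r(e)}]$. Comparison of projections in AF algebras gives two facts about projections $p,q\in A^{\mathbb T}$:

* $[q]=x^n[p]$ if and only if there is $t\in A_n$ with $t^*t=p$ and $tt^*=q$.
* Every class between $0$ and $[p]$ is represented by a subprojection of $p$ in $A^{\mathbb T}$.

*Existence* (compare [Ar, V1]). Let $\kappa$ be the given isomorphism, and enumerate the vertices $v_1,v_2,\dots$ of $E$. Since $\kappa$ preserves order and scale, there are increasing projections in $B^{\mathbb T}$ with classes $\kappa[p_{v_1}+\dots+p_{v_n}]$. Their differences are orthogonal projections $P_v$ of class $\kappa[p_v]$.

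Inside $P_v$, successively choose orthogonal projections $P_e$ of class $\kappa[q_e]$, for $s(e)=v$. If $v$ is regular, the remainder has class zero and therefore vanishes. Choose $t_e\in B_1$ with $t_e^*t_e=P_{r(e)}$ and $t_et_e^*=P_e$. This defines a morphism $\phi$ inducing $\kappa$. Similarly there is a morphism $\psi$ inducing $\kappa^{-1}$.

*Homotopy.* The morphism $\theta=\psi\phi$ induces the identity. So for finite $G$, the orthogonal families $(\theta(q_e),\theta(g_v))$ and $(q_e,g_v)$ are conjugate by a unitary of $(A^{\mathbb T})^\sim$. After conjugating, $\theta(s_e)=u_es_e$ with $u_e$ unitary in $q_eA^{\mathbb T}q_e$.

Unitary groups of AF algebras are connected, so Lemma 2.1(c) gives $\psi\phi\simeq\mathrm{id}$. Likewise $\phi\psi\simeq\mathrm{id}$. Theorem 7.2 gives an equivariant isomorphism $\alpha\simeq\phi$, and $\alpha$ induces $\kappa$.

*The stable statement.* Let $E$ be finite without sinks or sources. Define a graph $E'$ with vertices $E^0\times\mathbb N_0$, edges $E^1\times\mathbb N_0$, and
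$$s(e,i)=(s(e),i),\qquad r(e,i)=(r(e),0).$$
The elements $p_v\otimes e_{ii}$ and $s_e\otimes e_{i0}$ form a Cuntz–Krieger $E'$-family. They generate $A\otimes\mathbb K$, because $E$ has no sinks. By the gauge-invariant uniqueness theorem,
$$(C^*(E'),\gamma)\cong(A\otimes\mathbb K,\gamma\otimes\mathrm{id}).$$

We have $x^{-1}[p_v]=\sum_{s(e)=v}[p_{r(e)}]$. Since $E$ has no sources, we also have $x[p_v]\le[1]$. So $[1]$ is an order unit, and the scale of $A\otimes\mathbb K$ is the whole positive cone of $K_0^{\mathbb T}(A)$.

By the first part, the stabilized systems of $E$ and $F$ are therefore isomorphic exactly when their ordered modules are. These modules are Krieger's dimension triples [H2]. They are isomorphic exactly when the adjacency matrices are shift equivalent [LM, §7.5]. ∎
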